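\documentclass{amsart}

\usepackage{amssymb,amsthm}

\def\co{\colon\thinspace}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\CP}{{\mathbb{C}P}}
\newcommand{\Emb}{{\mathcal{E}}}
\newcommand{\dbar}{{\overline{\partial}}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ch}{ch}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\newtheorem*{nota}{Notation}

\begin{document}
\title[Non-isotopic symplectic balls]{Non-isotopic symplectic embeddings\\
of a ball into a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
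It is shown that in every dimension $2n\geq 8$ the space of symplectic
embeddings of the closed ball of capacity $c$ into the open ball of
capacity~$1$ is disconnected when $c$ is equal to, or slightly larger
than,~$1/2$. The same holds for embeddings into complex projective space.
Thus McDuff's connectedness theorem in dimension four does not extend to
these dimensions. The construction also shows that every closed
symplectic manifold of dimension at least six has arbitrarily small
capacities for which the space of ball embeddings is not equivalent,
under the natural map, to the symplectic frame bundle.
\end{abstract}

\maketitle

\section{Introduction}
Let $(M,\omega)$ be a connected symplectic manifold of dimension $2n$, and
$B(c)\subset\C^n$ the closed ball of capacity~$c$, that is, of radius
$\sqrt{c/\pi}$. A symplectic blow-up of $M$ of size $c$ is specified by a
point of the space $\Emb_c(M)$ of symplectic embeddings $B(c)\to M$.

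Any two such embeddings become isotopic on a sufficiently small ball.
Geiges and Pasquotto \cite[Section~4]{gepa07} use an interpolation of this
kind to show that the Chern classes of a blow-up are well defined. They point
out, with reference to McDuff~\cite{md84}, that the permissible size
depends on the compact family of choices under consideration, and they leave
open whether one can interpolate at a fixed size. For the blow-up of a point
this leads to two basic questions. Is $\Emb_c(M)$ connected?
And is $\Emb_c(M)$, at least for small~$c$, homotopy equivalent to
the bundle $\Fr(M)$ of symplectic frames?

In dimension four much is known. McDuff~\cite{md91} proved that $\Emb_c(M)$
is connected when $M$ is an open ball or $\CP^2$; for
extensions to other $4$-manifolds see \cite{bira96} and~\cite{md98}.
The homotopy type can change at critical values of $c$, as found by
Lalonde and Pinsonnault~\cite{lapi04}, cf.\ also~\cite{alp09}. The second
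question, for configurations of unparametrised balls, is posed by Anjos,
K\c{e}dra and Pinsonnault~\cite{akp26}, who answer it affirmatively
for~$\CP^2$. Disconnected embedding spaces are known to occur if the target is
the camel space, see~\cite{mctr93}, or if the ball is replaced by a polydisc or
certain other toric domains \cite{fhw94},~\cite{guus19}. To our knowledge,
both questions have remained open for the ball and for $\CP^n$ in all
dimensions above four.

The main result of the present paper (Theorem~\ref{thm:knot}) is that
{\em for $n\geq 4$ and $c\in[1/2,1/2+\delta]$, with some $\delta>0$ depending
on~$n$, there is a symplectic embedding $B(c)\to\Int B(1)$ that is not
isotopic to the inclusion, not even in~$\CP^n$.} We also prove
(Theorem~\ref{thm:small}) that {\em for every closed $M$ with $n\geq 3$ the
natural map $\Emb_c(M)\to\Fr(M)$ fails to be a weak homotopy equivalence for
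an open and dense set of small~$c$.}

Both results come from one construction. We choose $c$ such that some
homology class $C$ in the blow-up has zero area, and represent $C$ by an
isotropic surface. After the ball has been shrunk a little, this surface can
be made holomorphic. There are several ways of destroying the holomorphic
curve again, and each of them allows the ball to grow back to its former
size. For Theorem~\ref{thm:knot}, $C$ is the class of a line
passing twice through the centre of the ball. We obtain a path of balls
along which exactly one circle of such curves appears. An isotopy would
provide a moduli space bounded by this circle, and a parity argument shows
that the path can be chosen so that none exists.

The idea of detecting non-isotopy by moduli spaces that are
controlled by area is due to McDuff~\cite{md87}; for a recent development
see Smith and Ward~\cite{smwa26}. Our local model is a higher-dimensional
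relative of the families of symplectic forms that Kronheimer~\cite{kron98}
obtained from rational curves of negative self-intersection, and of
Seidel's fragile squared Dehn twist~\cite{seid08}. The point in higher
dimensions is that the core of the model is subcritical, so that Gromov's
$h$-principle places it in any blow-up, and with any framing.
Theorem~\ref{thm:knot} needs only the theory of simple holomorphic spheres
as in~\cite{mcsa12}. For Theorem~\ref{thm:small} we quote the
Gromov--Witten invariants of families.

\section{Balls and blow-ups}
\label{section:balls}
Write $\Emb(M)$ for the union of the spaces $\Emb_c(M)$, $c>0$, with the
$C^{\infty}$-topology obtained by rescaling all balls to a fixed one.
Any compact family of frames is realised by a family of small balls
(Darboux's theorem with parameters), and any two such realisations become
isotopic after shrinking (the Alexander trick). These statements also hold
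relative to a subfamily, so the map
\begin{equation}
\label{eqn:frames}
\Emb(M)\longrightarrow\Fr(M),\qquad \phi\longmapsto d\phi(0),
\end{equation}
is a weak homotopy equivalence. Hence $\Emb_c(M)\to\Fr(M)$ can only be a weak
equivalence if the groups $\pi_*(\Emb(M),\Emb_c(M))$ vanish.
Families and homotopies will always be taken to be smooth.

From now on $M$ is closed and $n\geq 3$. The blow-up associated with
$\phi\in\Emb_c(M)$ is formed by removing the interior of the image of
$\phi$ and collapsing the Hopf circles in the boundary, see~\cite{mcsa98}.
The collapsed boundary is the exceptional divisor $E\cong\CP^{n-1}$.
If $f$ denotes the blow-down map, the symplectic form lies in the class
$f^*[\omega]-c\,PD[E]$. The second homology of the blow-up
is $H_2(M)\oplus\Z\ell$, where $\ell$ is the class of a line in~$E$. The class
$C=A-m\ell$ has area $\omega(A)-mc$, and
\begin{equation}
\label{eqn:numbers}
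E\cdot C=m,\qquad c_1(C)=c_1(A)-m(n-1).
\end{equation}
A family in $\Emb(M)$ gives a smooth bundle of blow-ups, with a sub-bundle
of exceptional divisors. Over a contractible base we may trivialise this pair
of bundles and regard the family as one of symplectic forms on a fixed
manifold, with $E$ a fixed symplectic submanifold.

\begin{nota}
Lines in $\CP^n$ have area~$1$, so the complement of a hyperplane $H$ is
$\Int B(1)$. For other $M$ we set $H=\emptyset$. We fix
$\phi_*\in\Emb_c(M-H)$, write $(X,\omega_X)$ for its blow-up, and set
$D=E\cup H\subset X$.
\end{nota}

\begin{defn}
A closed $2$-form on $X$ is {\em admissible of size $c'$\/} if it lies in the
class $f^*[\omega]-c'PD[E]$ and restricts to a symplectic form on~$D$.
\end{defn}

The following is a version with parameters of the familiar correspondence
between blow-ups and balls, cf.~\cite{md91}.

\begin{lem}
\label{lem:down}
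Let $\Omega_{\tau}$, $\tau\in T$, be a family of admissible symplectic forms
of sizes~$c_{\tau}$, where $T$ is a closed disc. Suppose that one of them is
joined to $\omega_X$ by a path of admissible symplectic forms. Then
$(X,E,\Omega_{\tau})$ is isomorphic, compatibly with the identification of
second homology, to the family of blow-ups of a family
$\phi_{\tau}\in\Emb_{c_{\tau}}(M-H)$. If $T=[0,1]$ and $\Omega_0=\omega_X$,
we may take $\phi_0=\phi_*$.
\end{lem}

\begin{proof}
By dealing with the path first, we may assume that the member at a base
point of $T$ is the blow-up of a given ball in $M-H$.
All isotopies below are constructed
along the rays from this base point.

The forms $\Omega_{\tau}|_E/c_{\tau}$ are cohomologous, so Moser's theorem
identifies them with the standard form on $\CP^{n-1}$. The symplectic normal
bundles of $E$ can be identified as well, since $T$ is contractible. By the
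symplectic neighbourhood theorem, a neighbourhood of $E$ in
$(X,\Omega_{\tau})$ is then identified, smoothly in~$\tau$, with a
neighbourhood of the exceptional divisor in the standard blow-up of $\C^n$ of
size~$c_{\tau}$. Blowing down gives a family of closed symplectic manifolds
$M_{\tau}$ containing $H$ and, disjoint from it, a ball $B(c_{\tau})$. Their
symplectic class is constant, because $H_2(M_{\tau})=H_2(X-E)$.
So Moser's theorem identifies each $M_{\tau}$ with $(M,\omega)$.

If $H\neq\emptyset$, a further application of Moser's theorem parametrises the
resulting hypersurfaces in $M$ by symplectic embeddings of $(H,\omega)$.
As $H$ is simply connected, this family of embeddings is induced by a family of
Hamiltonian diffeomorphisms of~$M$. Their inverses move the balls into $M-H$.
\end{proof}

\section{The local model}
\label{section:model}
Let $S$ be a closed connected Riemann surface of genus $g$ with an area form
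$\sigma$ of total area~$1$. Let $N=\bigoplus N_j$ be a sum of Hermitian
holomorphic line bundles over $S$ of degrees $-d_j<0$, with curvatures
proportional to~$\sigma$. Our model is the complex $n$-manifold
$W=N\times Q$, in one of the following two cases.

\begin{itemize}
\item[(I)] $n\geq 4$, $S$ is the round sphere,
$N=T^*S\oplus\mathcal{O}(-1)^{n-3}$, and $Q=\R\times S^1$ with complex
coordinate $p+i\theta$.
\item[(II)] $n\geq 3$, $N$ has rank $n-1$, all $d_j$ are at least~$2$, and
$Q$ is a point. In this case we set $p=0$ and omit all terms involving~$Q$.
\end{itemize}

Points in the fibres of $N$ are denoted by $v=(v_j)$. We set
\[ K=\{v=0,\,p=0\},\qquad U_r=\{|v|^2+p^2<r^2\}.\]
Thus $K=S\times S^1$ in case (I) and $K=S$ in case (II), and in both cases
$\dim K<n$. Let $q\co W\to S$ be the projection and $\Lambda_z=q^{-1}(z)$.
Forms on $S$ are identified with their pull-backs to~$W$. Using the Chern
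connection, we write tangent vectors of $W$ as
\[ \xi=(h,w,\zeta)\in TS\oplus N\oplus TQ.\]
The angular form $\vartheta_j$ of $N_j$ satisfies
$d\vartheta_j=2\pi d_j\sigma$, so that
\[ \omega_0:=d\Bigl(\frac{1}{2}\sum|v_j|^2\vartheta_j\Bigr)+dp\wedge d\theta
=\mu\sigma+\omega_N+dp\wedge d\theta,\qquad \mu=\pi\sum d_j|v_j|^2.\]
Here $\omega_N$ is the standard symplectic form in the variable~$w$.
The form $\omega_0$ is degenerate precisely along $\{v=0\}$.

Consider the space $\Gamma=H^0(S;T^*S\otimes N^*)$, which is Serre dual to
$H^1(S;N)$. For $e\in\Gamma$ we write $|e|$ for the pointwise norm and $\|e\|$
for the $L^2$-norm. There is a holomorphic $1$-form $\lambda_e$ on $W$ given by
$\lambda_e(\xi)=e(v)h$, and
\begin{equation}
\label{eqn:dlambda}
d\lambda_e(\xi,\xi')=e(w)h'-e(w')h.
\end{equation}
Fix a nowhere vanishing $e_0\in\Gamma$ with $\|e_0\|=1$. In case (I) we take
a multiple of the projection $N\to T^*S$, and then $\Gamma=\C e_0$.
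In case (II) such a section exists because there are at least two bundles
$T^*S\otimes N_j^*$, and each has degree at least $2g$ and hence no base points.

\begin{lem}
\label{lem:nondeg}
Let $b=b(x,p)$ be a positive function of $x=|v|^2$ and $p$ with
$\partial b/\partial x\geq 0$. Then $\omega_0+d(b\re\lambda_{e_0})$ is
a symplectic form on~$W$.
\end{lem}

\begin{proof}
Over a given point of $S$, choose a unitary coframe $h=h_1+ih_2$ and unitary
coordinates in the fibre of $N$ such that $\lambda_{e_0}=Gh$, where $G$ is
$|e_0|$ times the first coordinate. With $\omega'=\omega_N+dp\wedge d\theta$
and the vertical $1$-form $\Theta=\Theta_1+i\Theta_2=b\,dG+G\,db$,
our form is
\[ \mu\,h_1\wedge h_2+\omega'+\Theta_1\wedge h_1-\Theta_2\wedge h_2.\]
Its $n$th power, divided by $n!$, equals
\[ h_1\wedge h_2\wedge\Bigl(\mu\frac{(\omega')^{n-1}}{(n-1)!}+
\Theta_1\wedge\Theta_2\wedge\frac{(\omega')^{n-2}}{(n-2)!}\Bigr).\]
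We have
\[ \Theta_1\wedge\Theta_2=\frac{i}{2}b^2\,dG\wedge d\overline{G}
+\frac{i}{2}b\,db\wedge(G\,d\overline{G}-\overline{G}\,dG),\]
and only the component of this form in the first coordinate plane contributes.
So we obtain the standard volume form times
\[ \mu+b^2|e_0|^2+2b\frac{\partial b}{\partial x}|G|^2>0.\qedhere\]
\end{proof}

In particular, $\omega_W:=\omega_0+\re d\lambda_{e_0}$ is symplectic.
For this form $K$ is isotropic and the hypersurfaces $\Lambda_z$ are
symplectic.

We now vary the section $e_0$ near $K$. Fix $r>0$ and a cut-off function
$\kappa=\kappa(|v|^2)$ with values in $[0,1]$ that equals $1$ near $v=0$
and vanishes for $|v|\geq r$.

\begin{defn}
In case (I), a {\em profile\/} is a smooth function $p\mapsto e(p)\in\Gamma$
with $\|e(p)\|\leq 1$ and $e(p)=e_0$ for $|p|\geq r$. In case (II), it is an
element $e=e(0)$ of the closed unit ball in~$\Gamma$. A profile is
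{\em nonsingular\/} if $e(p)$ is a non-zero element of $\Gamma$ for all~$p$.
\end{defn}

For $e\in\Gamma$, let $\gamma_e$ be the coexact real $1$-form on $S$ with
\[ d\gamma_e=\frac{1}{4}\bigl(\|e\|^2|e_0|^2-|e|^2\bigr)\sigma.\]
Its purpose is to compensate for the zeros of $e$ on~$S$. It vanishes for
$e\in\C e_0$, and so always in case~(I). Given a profile $e$,
consider the $\Gamma$-valued function $\hat{e}=(1-\kappa)e_0+\kappa e$ on~$W$.
For $\eps>0$ and $s\in\R$ set
\begin{align*}
\Omega_{s,e}&=\omega_0+s\sigma+
   d\bigl(\eps\re\lambda_{\hat{e}}+\eps^2\kappa\gamma_e\bigr),\\
J_e(h,w,\zeta)&=(ih,\,iw-\eps\beta_{\hat{e}}h,\,i\zeta).
\end{align*}
Here $\lambda_{\hat{e}}(\xi)=\hat{e}(v)h$, and $\beta_e\co TS\to N$ is defined
by $e(w)h=\langle w,\beta_eh\rangle$ for all~$w$, the Hermitian product being
linear in its first argument. The map $\beta_e$ is
antilinear, and
\begin{equation}
\label{eqn:beta}
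|\beta_eh|=|e||h|,\qquad e(\beta_eh)h=|e|^2|h|^2.
\end{equation}
It follows that $J_e$ is an almost complex structure for which the projections
to $S$ and $Q$ are holomorphic. Outside the compact set
\[ Z=\{|v|\leq r,\,|p|\leq r\}\subset U_{2r}\]
neither $\Omega_{s,e}$ nor $J_e$ depends on the profile.

In the next two lemmas we fix a compact family $e_{\tau}$, $\tau\in T$, of
profiles and take $\eps$ sufficiently small, depending on this family.

\begin{lem}
\label{lem:tame}
Let $e$ be a member of the family. On $\overline{U}_{2r}$ the form
$\Omega_{s,e}$ tames $J_e$ if $s>0$, and also if $s=0$ and $e$ is nonsingular.
\end{lem}

\begin{proof}
Under either assumption the quadratic form
\[ R(\xi)=\bigl(s+\mu+\eps^2|\hat{e}|^2+\eps^2\|e\|^2|e_0|^2\bigr)|h|^2
+|w|^2+|\zeta|^2\]
is positive definite. Outside the interior of $\{\kappa=1\}$ the function
$\mu$ has a positive lower bound, so there
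$\Omega_{s,e}(\xi,J_e\xi)=(1+O(\eps))R(\xi)$, uniformly in $s\geq 0$.
Where $\kappa\equiv 1$, equations (\ref{eqn:dlambda}) and (\ref{eqn:beta}) give
\begin{align*}
\Omega_{s,e}(\xi,J_e\xi)={}&(s+\mu)|h|^2+|w|^2+|\zeta|^2
-\eps\omega_N(w,\beta_eh)+\eps^2|e|^2|h|^2\\
&+\frac{\eps^2}{4}\bigl(\|e\|^2|e_0|^2-|e|^2\bigr)|h|^2
+\eps\re(dp\wedge\lambda_{de/dp})(\xi,J_e\xi).
\end{align*}
The last term is bounded by a constant times $\eps|\zeta||v||h|$, which is
$O(\eps)R(\xi)$ since $\mu\geq|v|^2$. Moreover,
\[ \eps|\omega_N(w,\beta_eh)|\leq\frac{1}{2}|w|^2+\frac{1}{2}\eps^2|e|^2|h|^2.\]
Hence $\Omega_{s,e}(\xi,J_e\xi)\geq(1/4-O(\eps))R(\xi)$.
\end{proof}

For the constant profile $e_0$ this computation is valid on all of $W$ and for
every~$\eps$, with no error term. Taking $\eps=1$, we see that $\omega_W$
tames an almost complex structure homotopic to the integrable one. In particular,
\begin{equation}
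\label{eqn:c1W}
\langle c_1(W,\omega_W),[S]\rangle=2-2g-\sum d_j.
\end{equation}

A curve in a family is called {\em regular\/} if the linearised Cauchy--Riemann
operator is surjective, where the parameter and the complex structure of the
domain are allowed to vary.

\begin{lem}
\label{lem:sections}
The $J_{e_{\tau}}$-holomorphic sections of $q\co U_{2r}\to S$ are precisely
the zero sections over those points of $Q$ where $e_{\tau}(p)=0$. They are
regular in the family if the map $(\tau,p)\mapsto e_{\tau}(p)$ is transverse
to $0\in\Gamma$.
\end{lem}

\begin{proof}
The $Q$-component of a holomorphic section is constant. Its $N$-component $v$
satisfies $\nabla_{ih}v=i\nabla_hv-\eps\beta_{\hat{e}}h$, that is,
\begin{equation}
\label{eqn:CR}
\dbar v=-\frac{i\eps}{2}\beta_{\hat{e}}.
\end{equation}
Since $H^0(S;N)=0$, the elliptic estimate gives $\sup|v|=O(\eps)$. So $\kappa=1$
along the section, and $\hat{e}$ is the constant element $e=e_{\tau}(p)$
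of~$\Gamma$. By (\ref{eqn:dlambda}) and (\ref{eqn:beta}), the $1$-form $e(v)$
on $S$ has differential $\eps|e|^2\sigma$. Stokes's theorem gives $e=0$,
and then $v=0$.

The same argument shows that the real linear map $e\mapsto[\beta_e]$ from
$\Gamma$ to $H^1(S;N)$ is injective. By Serre duality it is bijective. An
embedded curve is regular if the normal part of the linearised operator is
surjective. On the $TQ$-component, which is present only for $g=0$, this
operator is the surjective $\dbar$-operator on functions, with the constants
as its kernel. On the $N$-component it is
$\dot{v}\mapsto\dbar\dot{v}+\frac{i\eps}{2}\beta_{\dot{e}}$, where $\dot{e}$
is the variation of $e_{\tau}(p)$. Under the transversality assumption,
variations of $\tau$ and constant variations of $p$ give all
$\dot{e}\in\Gamma$, and these span the cokernel of~$\dbar$.
\end{proof}

\section{An embedding lemma}
We use Gromov's $h$-principle for subcritical isotropic immersions,
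see \cite[Section~3.4]{gr86} and \cite[Section~14.1]{elmi02},
in the following relative form. Let $Y$ be a compact manifold of dimension
less than~$n$, and $u$ a map from $Y$ to a symplectic $2n$-manifold that is an
isotropic embedding near $\partial Y$. Suppose that the pull-back of the
symplectic form is zero in $H^2(Y,\partial Y;\R)$, and that $u$ is covered by a
bundle monomorphism with isotropic image that equals $du$ near $\partial Y$.
Then this monomorphism is homotopic, through isotropic monomorphisms and
relative to a neighbourhood of $\partial Y$, to the differential of an
isotropic immersion.

(This reduces to the corresponding statement for contact targets. One
may take $u$ to be an embedding. The cohomological assumption gives a primitive
of the symplectic form near $u(Y)$ whose pull-back vanishes near $\partial Y$,
and one works in the contactisation of this neighbourhood.)

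In case (I), let $\Psi$ be a symplectic automorphism of the bundle $TW|_K$ that
is the identity outside a small $3$-ball in $K$, and on that ball represents a
generator of $\pi_3(U(n))$.

\begin{lem}
\label{lem:embed}
Let $u\co S\to X$ be a smooth map that meets $D$ transversely and positively,
with $u^{-1}(D)=\{z_1,\ldots,z_l\}$. Suppose that $C=u_*[S]$ satisfies
\[ \omega_X(C)=0,\qquad c_1(C)=2-2g-\sum d_j.\]
Then for small $r$ there is a symplectic embedding
$\iota\co(U_{4r},\omega_W)\to(X,\omega_X)$ such that $\iota|_K$ is homotopic to
$u\circ q$ and
\[ \iota^{-1}(D)=U_{4r}\cap(\Lambda_{z_1}\cup\cdots\cup\Lambda_{z_l}).\]
In case {\rm (I)} there are two such embeddings $\iota_0,\iota_1$ for which the
bundle maps $d\iota_1$ and $d\iota_0\circ\Psi$ from $TW|_K$ to $TX$ are
homotopic through fibrewise isomorphisms.
\end{lem}

\begin{proof}
We first define $\iota$ near $K_i=K\cap\Lambda_{z_i}$, which is a circle or a
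point. We may assume that the points $u(z_i)$ are distinct. Around them choose
disjoint Darboux balls in which $D=\C^{n-1}\times\{0\}$. By the symplectic
neighbourhood theorem, a neighbourhood of $K_i$ in $W$ can be identified with a
neighbourhood of $K_i\times\{0\}$ in $\Lambda_{z_i}\times\C$. We use a
trivialisation of the normal bundle homotopic to the one given by~$dq$.
Next, embed a neighbourhood of $K_i$ in $\Lambda_{z_i}$ symplectically into
$\C^{n-1}$, close to the origin. In case (I) we send $K_i$ to a small circle in
$\R^2\subset\C^{n-1}$; by the isotropic neighbourhood theorem this can be done
with any framing of the symplectic normal bundle of the circle. The product with
the identity of $\C$ defines $\iota$ near~$K_i$.

The complement of $D$ in the $i$th Darboux ball is homotopy equivalent to a
circle. On a punctured neighbourhood of $K_i$ in $K$, both $\iota$ and
$u\circ q$ have degree $1$ on a meridian and, in case~(I), degree $0$ on the
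$S^1$-factor. Interpolating inside the Darboux balls, we therefore find a map
$u'\co K\to X$, homotopic to $u\circ q$, that equals $\iota$ near
$K'=\bigcup K_i$, equals $u\circ q$ outside a larger neighbourhood of~$K'$,
and sends $K-K'$ into $X-D$.

The group $H_2(K,K')$ is freely generated by $[S]$ and, in case~(I), by the
cylinders $\alpha_i\times S^1$, where $\alpha_i$ is an arc from $z_1$ to $z_i$,
$i\geq 2$. The form $(u')^*\omega_X$ integrates to zero over $S$ by assumption.
It also does so over the cylinders. Indeed, the middle part of a cylinder is
mapped to an arc, and each end is mapped to a homotopy, inside a Darboux ball,
between a constant loop and a loop in~$\R^2$.

We now extend $d\iota$ to an isomorphism $\Phi\co TW|_K\to(u')^*TX$ of
symplectic vector bundles. Since $\dim K\leq 3$ and $\pi_2(U(n))=0$, the only
obstruction is the difference of first Chern classes in the free group
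$H^2(K,K';\Z)$. This vanishes on $[S]$ by~(\ref{eqn:c1W}). Its value on the
$i$th cylinder can be changed by any integer by changing the framing of the
$i$th circle in~$\C^{n-1}$. This does not affect the preceding arguments,
so we may assume that $\Phi$ exists.

Apply the $h$-principle to $\Phi|_{TK}$, with target $X-D$ and with $Y$ the
complement of a small open tubular neighbourhood of $K'$ in~$K$. This gives an
isotropic immersion $u''\co K\to X$ that equals $\iota$ near $K'$ and meets $D$
only along~$K'$. Since $2\dim K<2n$, generic local Hamiltonian perturbations of
its sheets away from $K'$ make $u''$ an embedding. The symplectic group fibres
over the space of isotropic frames, so the homotopy of $\Phi|_{TK}$ lifts to a
homotopy from $\Phi$ to a symplectic bundle isomorphism $\Phi''$
extending~$du''$, constant near~$K'$.

Extend $u''$ to a smooth embedding of a neighbourhood of $K$ that has
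differential $\Phi''$ along $K$ and equals $\iota$ near~$K'$. The pull-back of
$\omega_X$ agrees with $\omega_W$ at all points of $K$, and on a neighbourhood
of~$K'$. Moser's argument, with the radial homotopy operator of a tubular
neighbourhood, corrects this to a symplectic embedding by an isotopy that is
fixed on $K$ and near~$K'$. On a sufficiently small $U_{4r}$ the
preimage of $D$ is as claimed.

For the last statement, take the support of $\Psi$ disjoint from $K'$ and
carry out the construction once with $\Phi$ and once with $\Phi\circ\Psi$.
\end{proof}

\section{The deformation of the blow-up}
\label{section:deform}
Suppose that $A\in H_2(M)$ is represented by a map from~$S$, and that
$\omega(A)=mc$ for some integer $m>0$. If $H\neq\emptyset$, we take $S$ to be
a sphere and the map to be a rational curve transverse to~$H$. We can push the
map off the ball $\phi_*(B(c))$ without changing it near~$H$.
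The boundary of a small normal disc to $E$ is
contractible in a punctured neighbourhood of~$E$, so this disc can be completed
to a sphere in the class $-\ell$ meeting $D$ just once. By taking the
connected sum with $m$ such spheres, we represent
\[ C=A-m\ell\]
by a map $u\co S\to X$ that meets $D$ transversely and positively.
This class has zero area. Assume that $c_1(C)=2-2g-\sum d_j$, and identify
$U_{4r}$ with a subset of $X$ by means of Lemma~\ref{lem:embed}.

\begin{prop}
\label{prop:deform}
Let $e_{\tau}$, $\tau\in T$, be a compact family of profiles such that
$(\tau,p)\mapsto e_{\tau}(p)$ is transverse to~$0$, and let $T_0\subset T$ be a
compact set on which the profiles are nonsingular. Then there are $s_0>0$,
admissible forms $\Omega_{s,\tau}$ on $X$ of size $c-s/m$, $|s|\leq s_0$, and
almost complex structures $J_{\tau}$ on $X$ preserving $TE$, all depending
smoothly on the parameters, with the following properties.
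\begin{itemize}
\item[(i)] If $e_{\tau}\equiv e_0$, then $\Omega_{0,\tau}$ is joined to
$\omega_X$ by admissible symplectic forms of size~$c$.
\item[(ii)] $\Omega_{s,\tau}$ tames $J_{\tau}$, and hence is symplectic, if
$s>0$ or $\tau\in T_0$.
\item[(iii)] $J_{\tau}=J_{e_{\tau}}$ on $U_{2r}$. The only
$J_{\tau}$-holomorphic stable maps of genus $g$ in the class $C$, without marked
points, are the regular curves of Lemma~\ref{lem:sections}.
\end{itemize}
\end{prop}

\begin{proof}
Choose $\eps<1$ as required for Lemmas \ref{lem:tame} and~\ref{lem:sections}.
Let $\chi$ be a non-increasing function of $|v|^2+p^2$ that equals $1$ near
$\overline{U}_{2r}$ and $0$ outside~$U_{3r}$. By Lemma~\ref{lem:nondeg}, the forms
\[ \omega_X-t(1-\eps)\,d(\chi\re\lambda_{e_0}),\qquad 0\leq t\leq 1,\]
are symplectic. They agree with $\omega_X$ on $D$, since $\lambda_{e_0}$
restricts to zero on each~$\Lambda_z$. Call the last of them~$\Omega$.
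Near $\overline{U}_{2r}$ it equals $\Omega_{0,e_0}$. Extend $J_{e_0}$ from
$\overline{U}_{2r}$ to an $\Omega$-tame almost complex structure $J$ on $X$
that preserves~$TE$.

Classes in $H^2(U_{4r};\R)$ are determined by their value on $[S]$, and
$E\cdot C=m$. So $PD[E]/m$ has a representative $\rho$ that equals $\sigma$
on~$U_{3r}$. Define
\[ (\Omega_{s,\tau},J_{\tau})=\left\{\begin{array}{ll}
(\Omega_{s,e_{\tau}},J_{e_{\tau}}) & \mbox{on }U_{2r},\\
(\Omega+s\rho,J) & \mbox{on }X-Z.
\end{array}\right.\]
The definitions agree on the overlap. The form $\Omega_{s,\tau}$ is cohomologous
to $\omega_X+s\rho$ and has the same restriction to~$D$. So it is admissible for
small~$|s|$, and (i) holds. Statement (ii) follows for small $s_0$ from
Lemma~\ref{lem:tame} and the openness of the taming condition.

Every point outside $U_{2r}$ is the centre of a ball of fixed radius disjoint
from~$Z$. On such balls $J_{\tau}=J$, and this structure is uniformly tamed by
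$\Omega+s\rho$ for small~$|s|$. By the monotonicity lemma there is $\hbar>0$,
independent of $\tau$ and of small $s>0$, such that a non-constant closed
$J_{\tau}$-curve through such a point has $\Omega_{s,\tau}$-area at
least~$\hbar$. Take $s_0<\hbar$. A stable map in the class $C$ has area $s_0$
with respect to $\Omega_{s_0,\tau}$, so it lies in~$U_{2r}$. There the area of
each component is $s_0$ times its degree over~$S$. Thus there is exactly one
non-constant component, and $q$ maps it biholomorphically onto~$S$. This
component accounts for the whole genus, so stability rules out constant
components. Now apply Lemma~\ref{lem:sections}.
\end{proof}

\section{A cohomological lemma}
In this section and the next, $M=\CP^n$. We write $L$ for the class of a line
and set $C=L-2\ell$. By (\ref{eqn:numbers}) we have $c_1(C)=3-n$.

Let $P\to\Sigma$ be a bundle of Riemann spheres over a closed, connected,
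oriented surface. Write $F\in H^2(P;\Z)$ for the pull-back of the orientation
class of~$\Sigma$, and $\psi\in H^2(P;\Q)$ for half the first Chern class of the
vertical tangent bundle. The class $F$ is primitive and generates the kernel of
the restriction of $H^2(P;\Z)$ to a fibre. We have $F^2=0$ and $\psi F=1$.
Also $\psi^2=0$, because $4\psi^2$ is the pull-back of the first Pontryagin
class of a rank three bundle over~$\Sigma$. For a complex vector bundle $V$
over $P$ set
\[ I(V)=\int_P\bigl(\ch_2(V)+c_1(V)\psi\bigr).\]
By the index theorem for families~\cite{atsi71}, this is the degree of the index
bundle of any family of complex linear Cauchy--Riemann operators on $V$
along the fibres.

\begin{lem}[Parity lemma]
\label{lem:parity}
Let $u\co P\to X$ be a continuous map that sends the fibres to spheres in the
class~$C$. Let $V$ be a complex vector bundle over $P$ of degree $3-n$ on the
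fibres. Suppose that, as a real bundle, $V$ is obtained from $u^*TX$ by regluing
along the boundary of a $4$-ball with the image in $\pi_3(SO(2n))$ of a generator
of $\pi_3(U(n))$. Then $I(V)$ is odd.
\end{lem}

\begin{proof}
Write $\eta_H$ and $\eta_E$ for the Poincar\'e duals of $H$ and~$E$. Then
$\eta_H\eta_E=0$, and the blow-up formula \cite[Section~8]{gepa07} gives
\[ c_1(X)=(n+1)\eta_H-(n-1)\eta_E,\qquad
\ch_2(X)=\frac{n+1}{2}(\eta_H^2+\eta_E^2).\]
Since $E\cdot C=2$, we have $u^*\eta_E=2\psi+\nu F$ with $\nu\in\Z$.
From $H\cdot C=1$ and $\eta_H\eta_E=0$ we get $u^*\eta_H=\psi-\frac{\nu}{2}F$.
Hence
\[ I(u^*TX)=\frac{n+1}{2}(-\nu+4\nu)-\frac{n+1}{2}\nu-(n-1)\nu=2\nu.\]

A generator of $\pi_3(U(n))$ defines a bundle over $S^4$ with $c_2=\pm 1$. So the
regluing changes $\ch_2=p_1/2$ by~$\pm 1$. The difference $c_1(V)-u^*c_1(X)$
vanishes on the fibres, so it is a multiple of~$F$. It is an even multiple,
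since the regluing does not change~$w_2$. Thus $I(V)-I(u^*TX)$ is odd.
\end{proof}

\section{The non-isotopy theorem}

\begin{thm}
\label{thm:knot}
For every $n\geq 4$ there is $\delta>0$ with the following property. For each
$c\in[1/2,1/2+\delta]$ there is a symplectic embedding of the $2n$-dimensional
ball $B(c)$ into $\Int B(1)\subset\CP^n$ that is not isotopic to the inclusion
through symplectic embeddings $B(c)\to\CP^n$. In particular, the spaces
$\Emb_c(\Int B(1))$ and $\Emb_c(\CP^n)$ are not path-connected.
\end{thm}

We construct two embeddings and show that they cannot both be isotopic to the
inclusion.

Let $\phi_*$ be the inclusion of $B(1/2)$. Then $C=L-2\ell$ has zero area, and
in case (I) of the local model we have
\[ 2-2g-\sum d_j=2-2-(n-3)=c_1(C).\]
So we are in the situation of Section~\ref{section:deform}, with a choice of two
embeddings $\iota_0,\iota_1$ of the same set~$U_{4r}$. Let $\varrho\co\R\to[0,1]$
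be a non-decreasing function that equals $0$ for $p\leq -r$ and $1$ for $p\geq r$,
with $\varrho(0)=1/2$ and $\varrho'(0)>0$. Consider the profiles
\[ e_t(p)=\bigl(1-t+t\exp(2\pi i\varrho(p))\bigr)e_0,\qquad t\in[0,1].\]
The map $(t,p)\mapsto e_t(p)$ has a single zero, at $(1/2,0)$, and this zero is
transverse. Apply Proposition~\ref{prop:deform} to both embeddings, with
$T_0=\{|t-1/2|\geq 1/4\}$ and with the same $\kappa$, $\eps$ and~$s_0$.
Set $\delta=s_0/2$.

Given $c\in[1/2,1/2+\delta]$, choose a function $s\co[0,1]\to[-s_0,s_0]$ that is
positive on $[1/4,3/4]$, with $s(0)=0$ and $s(1)=1-2c$. The path in part (i) of
the proposition, followed by $\Omega_{s(t),t}$, is a path of admissible
symplectic forms starting at~$\omega_X$. Along it we have tame almost complex
structures preserving~$TE$: the $J_t$ on the second part, and any continuation
of them on the first part, where $C$ has zero area. The moduli space of stable
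spheres in the class $C$ over this path is a regular circle. It consists of the
spheres $\iota_j(S\times\{\theta\})$, $\theta\in S^1$, at $t=1/2$.

For $j=0,1$, Lemma~\ref{lem:down} turns this path of forms into a path in
$\Emb(\Int B(1))$ from $\phi_*$ to an embedding $\phi^j$ of~$B(c)$.

\begin{lem}
\label{lem:bound}
Suppose that $\phi^j$ is isotopic to the inclusion in $\Emb_c(\CP^n)$. Then the
path of symplectic forms and tame almost complex structures on $X$ extends to a
family over a square, with the path as its bottom side and independent of the
second parameter near that side, such that the moduli space of stable spheres
in the class $C$ is a compact orientable surface of simple regular curves,
bounded by the circle above.
\end{lem}

\begin{proof}
Continue the path from $\phi_*$ to $\phi^j$ by the assumed isotopy, and then
return to $\phi_*$ by restriction. Since $\CP^n$ is simply connected, the weak
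equivalence (\ref{eqn:frames}) shows that $\pi_1(\Emb(\CP^n))$ is generated by
loops of unitary reparametrisations of~$\phi_*$. After appending such a loop we
have a contractible loop. This gives a family of balls over a square, with the
original path as its bottom side and with capacities at least $1/2$ on the other
three sides. We make the family independent of the second parameter on a closed
collar of the bottom side. Now blow up, and extend the given trivialisation over
the collar to the whole square. This yields symplectic forms $\Omega_{\tau}$ on $X$
for which $E$ is symplectic, $L$ has area~$1$ and $\ell$ has area $c_{\tau}>0$.
On the other three sides $C$ has area $1-2c_{\tau}\leq 0$, so there are no
curves in this class there.

Extend the almost complex structures from the collar to a tame family
preserving~$TE$. A simple sphere not contained in $E$ has injective points
outside~$E$. So for a generic extension all such spheres with parameter outside
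the collar are regular in the family, see \cite[Chapter~3]{mcsa12}.

Consider a stable sphere in the class $C$ with parameter outside the collar. Its
non-constant components in $E$ represent positive multiples of~$\ell$. Any other
non-constant component represents a class $dL-m\ell$ with $m\geq 0$, by positivity
of intersections, and then $d\geq 1$, by positivity of area. So there is exactly one
component not contained in~$E$. It is simple and represents $L-m\ell$ with
$m\geq 2$, where $m=2$ only if there are no further components. By
(\ref{eqn:numbers}), such spheres form a manifold of dimension
\[ 2(n-3)+2\bigl(n+1-m(n-1)\bigr)+2=2-2(m-2)(n-1).\]
This is negative for $m\geq 3$. Hence every stable sphere in the class $C$ is a
simple regular sphere; over the collar we know this already. By Gromov
compactness the moduli space is a compact surface. It carries the usual
orientation, and its boundary is the part over the bottom side.
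\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:knot}]
Suppose that both $\phi^0$ and $\phi^1$ are isotopic to the inclusion
in~$\Emb_c(\CP^n)$. Let $\Sigma_j$ be the component with non-empty boundary of the
moduli space in Lemma~\ref{lem:bound}. Let $P_j\to\Sigma_j$ be the universal
curve and $u_j\co P_j\to X$ the evaluation map. Then $\partial P_j=K$ and
$u_j|_K=\iota_j|_K$. Gluing gives a bundle of Riemann spheres
\[ P=P_0\cup_KP_1\longrightarrow\Sigma=\Sigma_0\cup_{S^1}\Sigma_1\]
over a closed, connected, orientable surface. Each $u_j^*TX$ is a complex vector
bundle, with the almost complex structure belonging to the parameter of the
curve. Over $K$ both are identified, by $d\iota_0$ and $d\iota_1$, with the
complex bundle $TW|_K$. So they fit together to a complex vector bundle $V$ over~$P$,
of degree $3-n$ on the fibres.

Insert a cylinder $K\times[0,1]$ between $P_0$ and $P_1$; this changes neither $P$
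nor $V$ up to isomorphism. The homotopy of bundle maps in Lemma~\ref{lem:embed}
covers a homotopy between $\iota_0|_K$ and $\iota_1|_K$, which combines with $u_0$
and $u_1$ to a map $u\co P\to X$. The same homotopy shows that the real bundle $V$
is obtained from $u^*TX$ by regluing along $K$ with $\Psi^{\pm 1}$. Since $\Psi$ is
supported in a $3$-ball, Lemma~\ref{lem:parity} applies. Thus $I(V)$ is odd.

On the other hand, the linearised Cauchy--Riemann operators
\[ \R^2\oplus\Omega^0(P_x;V)\longrightarrow\Omega^{0,1}(P_x;V),\qquad
x\in\Sigma,\]
with $\R^2$ the tangent space of the square, form a continuous family over all
of~$\Sigma$. Indeed, along the circle both halves give the operators of the same
local model. All these operators are surjective. Their kernel bundle
$\mathcal{K}$ contains the bundle $\mathcal{A}$ of holomorphic vector fields on
the fibres, and $\mathcal{K}/\mathcal{A}$ restricts to $T\Sigma_j$
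over~$\Sigma_j$.

The bundle $\mathcal{A}$ is associated with the adjoint representation of
$PSL_2(\C)$, so its first Chern class vanishes. Along the circle,
$\mathcal{K}/\mathcal{A}$ is framed by $\partial_{\theta}$ and the direction of
the second parameter. The obstruction to extending this framing over $\Sigma_j$
is, up to sign, the Euler characteristic of~$\Sigma_j$. This is odd, because
$\Sigma_j$ is orientable with one boundary component. So the orientable plane
bundle $\mathcal{K}/\mathcal{A}$ has even Euler number, and $w_2(\mathcal{K})=0$.

Finally, $\mathcal{K}$ is stably isomorphic to the index bundle of the real linear
Cauchy--Riemann operators on $V$ obtained by omitting the summand~$\R^2$. These
can be deformed linearly to their complex linear parts. Hence
$\langle w_2(\mathcal{K}),[\Sigma]\rangle$ is the reduction of $I(V)$
modulo~$2$, and $I(V)$ is even. This contradiction proves the theorem.
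\end{proof}

\begin{rems}
(1) The embedding in Theorem~\ref{thm:knot} is not the restriction of any
compactly supported symplectomorphism of $\Int B(1)$, whether isotopic to the
identity or not. For, by conjugating such a map with dilations and then with a
Hamiltonian isotopy, one deforms it into a map supported outside~$B(c)$.

(2) Apart from the dimension condition in the $h$-principle, the argument would
also work for $n=3$. In that case $K$ would have to be an embedded Lagrangian
submanifold, and we do not know whether the theorem holds. Nor do we have an
estimate for~$\delta$, or any information on connectedness for $c<1/2$. The theorem
concerns isotopy classes of embeddings; it does not say that the two blown-up
manifolds fail to be symplectomorphic.
\end{rems}

\section{Small balls}
\label{section:small}

\begin{thm}
\label{thm:small}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension
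$2n\geq 6$, and let $a=\omega(A_0)>0$ for some $A_0\in H_2(M;\Z)$. There is
$c_0>0$ such that for each $c\in(0,c_0)\cap\Q a$ there are infinitely many $k$ with
the following property: for some $\delta>0$ and all $c'\in[c,c+\delta]$, the group
$\pi_{2k}(\Emb(M),\Emb_{c'}(M))$, with a suitable base point, contains an element
of infinite order.

In particular, the capacities $c$ for which $\Emb_c(M)\to\Fr(M)$ is not a weak
homotopy equivalence contain an open and dense subset of $(0,c_0)$.
\end{thm}

We need the Gromov--Witten invariants of families of symplectic forms, as defined
in \cite[Section~2]{brle00} on the basis of~\cite{liti98}. Consider a family of
symplectic forms on a closed manifold $X$, parametrised by a closed oriented
manifold of dimension~$2k$, and suppose that the stable maps of genus $g$ in the
class $C$ have virtual dimension $-2k$. Then there is a rational number that
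depends only on $g$, $C$ and the homotopy class of the family. If, for some family
of tame almost complex structures, the moduli space consists of finitely many
regular embedded curves, this number is their signed count.

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Represent $A_0$ by a map from a connected surface of genus~$g_0$, with $g_0=0$
if $M=\CP^n$. Choose $c_0>0$ such that $\Emb_c(M-H)$ is non-empty and
\begin{equation}
\label{eqn:c0}
c\,\bigl(2g_0+c_1(A_0)\bigr)<(n-1)a
\end{equation}
for all $c\in(0,c_0)$. Write a given $c\in(0,c_0)\cap\Q a$ as $ja/m$ with positive
integers $j,m$; these can be taken arbitrarily large. The class $A=jA_0$ is
represented by a connected surface $S$ of genus $g=jg_0$, and $C=A-m\ell$ has zero
area in a blow-up $X$ of size~$c$. By (\ref{eqn:numbers}),
\[ 2-2g-c_1(C)=2+m\Bigl(n-1-\frac{c}{a}\bigl(2g_0+c_1(A_0)\bigr)\Bigr),\]
and by (\ref{eqn:c0}) this tends to infinity with~$m$. For large $m$ we can
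therefore write it as $d_1+\cdots+d_{n-1}$ with all summands at least~$2$, and
use case (II) of the local model. By Riemann--Roch,
\begin{equation}
\label{eqn:k}
k:=\dim_{\C}\Gamma=d_1+\cdots+d_{n-1}+(n-1)(g-1)=-(n-3)(1-g)-c_1(C).
\end{equation}
So $k$ tends to infinity with $m$, and the stable maps of genus $g$ in the class
$C$ have virtual dimension~$-2k$.

Apply Proposition~\ref{prop:deform} with $T$ the closed unit ball of~$\Gamma$,
the profile at $\tau$ being $\tau$ itself, and with $T_0=\{\|\tau\|\geq 1/2\}$. Set
$\delta=s_0/m$. Given $c'\in[c,c+\delta]$, choose a function
$s\co T\to[-s_0,s_0]$ that is positive for $\|\tau\|\leq 1/2$ and equals $m(c-c')$
near $\partial T$. The forms $\Omega_{s(\tau),\tau}$ are admissible and symplectic.
The one at $\tau=e_0$ is joined to $\omega_X$ through such forms, by parts (i) and
(ii) of the proposition. Lemma~\ref{lem:down} gives a map
\[ (T,\partial T)\longrightarrow(\Emb(M-H),\Emb_{c'}(M-H)).\]
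By part (iii), its family of blow-ups carries tame almost complex structures with
exactly one stable map of genus $g$ in the class~$C$. This curve lies over $\tau=0$
and is embedded and regular.

Suppose that $\nu$ times the class of this map vanishes in
$\pi_{2k}(\Emb(M),\Emb_{c'}(M))$ for some $\nu>0$. Then there is a null-homotopic
map $S^{2k}\to\Emb(M)$ that agrees with our family on $\nu$ disjoint, positively
oriented discs and sends their complement into $\Emb_{c'}(M)$. Blow up, and
trivialise over a null-homotopy. This gives a family of symplectic forms on $X$
over $S^{2k}$ that is homotopic to a constant family of size~$c'$. At size $c'$ the
class $C$ has area $m(c-c')\leq 0$, and so is not represented by any curve. It follows
that the Gromov--Witten invariant of the family is zero. It also follows that, if we
extend the almost complex structures given over the $\nu$ discs to a tame family over
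$S^{2k}$, the moduli space consists of $\nu$ regular embedded curves of equal sign.
This is a contradiction.
\end{proof}

\section{Special cases}
We conclude by making Theorem~\ref{thm:small} explicit for the ball.
Throughout, $n\geq 3$.

\vspace{1mm}

(1) {\em Rational capacities:} For $M=\CP^n$ and $A_0=L$, condition
(\ref{eqn:c0}) allows us to take $c_0=(n-1)/(n+1)$. The balls constructed above
avoid~$H$, so the relative homotopy classes come from $\Int B(1)$, and they have
infinite order there too. Now $\Emb(\Int B(1))$ is weakly equivalent to $U(n)$,
whose homotopy groups in even degrees are finite. By the exact sequence of the pair,
for every rational $c<(n-1)/(n+1)$ the kernel of
\[ \pi_{2k-1}\bigl(\Emb_c(\Int B(1))\bigr)\longrightarrow\pi_{2k-1}(U(n))\]
contains an element of infinite order for infinitely many~$k$. By
Proposition~\ref{prop:deform}~(i), the inclusion may be taken as the base point.

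\vspace{1mm}

(2) {\em The capacities $1/m$:} Take $c=1/m$ with $m\geq 3$, and $C=L-m\ell$.
Then $2-c_1(C)=(m-1)(n-1)$, so we may choose $N=\mathcal{O}(1-m)^{n-1}$, and
(\ref{eqn:k}) gives $k=(m-2)(n-1)$. For instance, let $n=m=3$. The unitary
rotations of the ball account for one infinite cyclic subgroup of $\pi_3$, mapping
isomorphically to $\pi_3(U(3))$, and our construction gives another one in the
kernel. So the third homotopy group of the space of symplectic embeddings of the
six-dimensional ball $B(1/3)$ into $\Int B(1)$ has rank at least two.

\end{document}
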